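\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\journal{}

\begin{document}

\begin{frontmatter}
\title{Free Boundary Regularity for the Fully Nonlinear Obstacle Problem without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
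We determine the dimensions in which Caffarelli's theorem on the obstacle problem $F(D^2u)=\chi_{\{u>0\}}$ holds for every uniformly elliptic $F$. In the plane, the free boundary is $C^{1,\alpha}$ near each point where the contact set has positive density. In every dimension $n\geq3$ this is false, even for smooth $F$. For $n\geq5$ the contact set can be a convex cone other than a half-space, so Lipschitz free boundaries need not be $C^1$. A pointwise criterion survives in all dimensions: a point is regular if the contact set almost contains a half ball centered there.
\end{abstract}

\begin{keyword}
Obstacle problem \sep Free boundary \sep Boundary regularity \sep Fully nonlinear elliptic equation \sep Viscosity solution
\MSC[2020] 35R35 \sep 35B65 \sep 35J60 \sep 35D40
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{S1}
The regularity theory of the obstacle problem
\begin{equation}\label{OP}
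F(D^2u)=\chi_{\{u>0\}},\qquad u\geq0,
\end{equation}
rests on a theorem of Caffarelli \cite{C77,C98}: for the Laplacian, the free boundary is a $C^1$ hypersurface near every point where the contact set $\{u=0\}$ has positive density. Higher regularity then follows from Kinderlehrer and Nirenberg \cite{KN}. The theorem was extended to convex $F$ by Lee \cite{Lee} and, for a wider class of problems, by Figalli and Shahgholian \cite{FS}. The remaining free boundary points were studied by Savin and Yu \cite{SY}, again for convex $F$. Convexity of $F$ is used in an essential way. It makes pure second derivatives of $u$ supersolutions, which forces the blow-ups to be convex.

At a fixed boundary, convexity is not needed. Building on Krylov's estimate \cite{Kr}, Silvestre and Sirakov \cite{SS} proved boundary $C^{2,\alpha}$ regularity for every uniformly elliptic $F$, and Lian and Zhang \cite{LZ} did so under pointwise conditions on the domain. The main step in \cite{LZ} shows that a $C^{1,\alpha}$ boundary suffices at a point where the gradient vanishes. This is exactly the situation on a free boundary, and such estimates were used in \cite{LZ2} to obtain higher regularity of free boundaries. It is therefore natural to ask whether Caffarelli's theorem also holds for every uniformly elliptic $F$, for instance for Isaacs operators. As far as we know, this has not been decided in any dimension. We show that it holds if and only if $n=2$.

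The positive results are proved by compactness. We apply the scheme of \cite[Section 3]{LZ} to the tangential derivatives of $u$, which gives an improvement of flatness in the spirit of \cite{An}. In the plane, quasiregular maps provide the minimum principle that Caffarelli's convexity argument requires.

In the counterexamples we construct the function first and the operator afterwards, as in \cite{NV07}. The example in $\R^3$ is built on an exactly self-similar solution with bounded Hessian, whose trace on a plane is nonnegative and vanishes on an open set. The known nonclassical solutions cannot be used here, since they begin in dimension five (see \cite{NTV,Chu}). Our solution repeats one building block, which is a partial Legendre transform of a perturbed harmonic cubic. Legendre transforms of almost degenerate functions were used for the special Lagrangian equation in \cite{NV10,WY}. We then open thin lenses of contact, as in Schaeffer's examples \cite{Sch}. The example in $\R^5$ starts from the solution of Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV}.

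Throughout, $F$ is uniformly elliptic, i.e.,
\[
M^-(M-N,\lambda,\Lambda)\leq F(M)-F(N)\leq M^+(M-N,\lambda,\Lambda),
\]
and in \eqref{OP} we assume $F(0)=0$. For the Pucci operators $M^\pm$ and the class $S(\lambda,\Lambda,0)$, see \cite{CC}. Constants depending only on $n,\lambda,\Lambda$ are called universal.

\begin{definition}
A solution of \eqref{OP} in an open set $D$ is a continuous function $u\geq0$ such that, in the viscosity sense, $F(D^2u)\leq1$ in $D$ and $F(D^2u)=1$ in $\Omega=\{u>0\}$. Its free boundary is $\Gamma=\partial\Omega\cap D$. A point of $\Gamma$ is \emph{regular} if, near this point, $\Omega$ is one side of a $C^1$ hypersurface.
\end{definition}

Our main results are the following two theorems.

\begin{theorem}\label{t-plane}
Let $n=2$, let $u$ solve \eqref{OP} in $B_1$ and let $0\in\Gamma$. If
\[
\limsup_{r\to0}\frac{|\{u=0\}\cap B_r|}{|B_r|}>0,
\]
then $0$ is regular and $\Gamma$ is $C^{1,\alpha}$ near $0$ for a universal $\alpha>0$. If $F\in C^\infty$, then $\Gamma$ is $C^\infty$ near $0$.
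\end{theorem}

\begin{theorem}\label{t-three}
Let $n\geq3$. There exist a uniformly elliptic $F\in C^\infty$, a number $0<\theta<1$ and a solution $u$ of \eqref{OP} in $\R^n$ with bounded Hessian such that $0\in\Gamma$, $u(\theta x)=\theta^2u(x)$,
\[
\inf_{r>0}\frac{|\{u=0\}\cap B_r|}{|B_r|}>0,
\]
and every neighborhood of $0$ meets infinitely many components of the interior of $\{u=0\}$. In particular, $0$ is not regular.
\end{theorem}

\begin{remark}
For $n=3$ we can take $F(M)=\tr M$ outside an arbitrarily small ball around the matrix $e_3\otimes e_3$, with fixed ellipticity constants. The solution is one of its own blow-ups. Thus blow-ups need not be convex, homogeneous or unique.
\end{remark}

In higher dimensions even the Lipschitz regularity of $\Gamma$ does not help.

\begin{theorem}\label{t-cone}
Let $n\geq5$. There exist a uniformly elliptic $F\in C^\infty$, a smooth uniformly convex body $K\subset\R^4$ and a solution $u$ of \eqref{OP} in $\R^n$, homogeneous of degree two, such that
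\[
\{u=0\}=\{(zy,z)\,|\,y\in K,\ z\geq0\}\times\R^{n-5}.
\]
\end{theorem}

The following criterion holds in all dimensions. The universal exponents $\alpha_1,\alpha_2$ are those of Lemmas \ref{l-Kr} and \ref{l-LZ}.

\begin{theorem}\label{t-flat}
Let $n\geq2$ and $0<\alpha<\min(\alpha_1,\alpha_2)$. There are $\eps_0,r_0,C>0$, depending only on $n,\lambda,\Lambda,\alpha$, with the following property. Let $u$ solve \eqref{OP} in $B_1$, let $0\in\Gamma$ and suppose that
\[
|\Omega\cap B_1\cap\{x_n<0\}|\leq\eps_0.
\]
Then $\Omega\cap B_{r_0}=\{x_n>g(x')\}\cap B_{r_0}$ with $g\in C^{1,\alpha}$. If $y\in\Gamma\cap B_{r_0}$ has inner normal $\nu$, and $\gamma_\nu$ is defined by $F(\gamma_\nu\,\nu\otimes\nu)=1$, then
\begin{equation}\label{e-exp}
\big|u(x)-\tfrac12\gamma_\nu((x-y)\cdot\nu)^2\big|\leq C|x-y|^{2+\alpha},\quad\forall~x\in\Omega\cap B_{r_0}.
\end{equation}
If $F\in C^\infty$, then $g\in C^\infty$.
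\end{theorem}

\begin{remark}
A linear change of variables brings the cone of Theorem \ref{t-cone} arbitrarily close to a half-space. Hence, for $n\geq5$, $\eps_0$ must depend on the ellipticity constants. We do not know whether Lipschitz free boundaries are regular for $n=3,4$, or whether Theorem \ref{t-plane} holds for all concave $F$ when $n\geq3$.
\end{remark}

Section \ref{S2} collects the tools. Theorems \ref{t-flat} and \ref{t-plane} are proved in Sections \ref{S3} and \ref{S4}, Theorem \ref{t-three} in Section \ref{S5} and Theorem \ref{t-cone} in Section \ref{S6}.

\begin{notation}~
\begin{enumerate}
\item $x=(x',x_n)$, $B_r=B_r(0)$ and $B_r^+=B_r\cap\{x_n>0\}$.
\item $S^n$: the symmetric $n\times n$ matrices, identified with quadratic forms. A form is \emph{indefinite} if it takes both positive and negative values.
\item $h_\nu(x)=\frac12\gamma_\nu((x\cdot\nu)^+)^2$ for $|\nu|=1$: the half-space solution. Note that $1/\Lambda\leq\gamma_\nu\leq1/\lambda$.
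\item $u_{y,r}(x)=u(y+rx)/r^2$. A blow-up at $y$ is a limit of $u_{y,r_k}$ with $r_k\to0$.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{S2}
We quote three results. The first is Krylov's estimate \cite{Kr}, in the form of \cite[Lemma 2.1]{LZ}. The second is \cite[Theorem 4.2]{LZ}. The third is Savin's theorem on small perturbations \cite{Sa}.

\begin{lemma}\label{l-Kr}
If $v\in S(\lambda,\Lambda,0)$ in $B_1^+$, $|v|\leq1$ and $v=0$ on $\{x_n=0\}$, then $|v-ax_n|\leq C|x|^{1+\alpha_1}$ in $B_{1/2}^+$ for some $|a|\leq C$. Here $C$ and $\alpha_1\in(0,1)$ are universal.
\end{lemma}

\begin{lemma}\label{l-LZ}
There is a universal $\alpha_2\in(0,1)$ such that the following holds for $0<\alpha<\alpha_2$. Let $\partial D$ be $C^{1,\alpha}$ at $0$, $F(0)=0$ and $F(D^2v)=0$ in $D\cap B_1$. Suppose that $|v|\leq1$, $Dv(0)=0$ and $|v|\leq|x|^{2+\alpha}$ on $\partial D\cap B_1$. Then $|v-P|\leq C|x|^{2+\alpha}$ in $D\cap B_{r_1}$ for a quadratic polynomial $P$, where $C$ and $r_1$ depend only on $n,\lambda,\Lambda,\alpha$ and the $C^{1,\alpha}$ seminorm of $\partial D$ at $0$.
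\end{lemma}

\begin{lemma}\label{l-Sa}
Let $P$ be a quadratic polynomial, and let $F$ be $C^2$ on the closed ball of radius $\delta$ around $D^2P$. There are $c,\alpha>0$, depending only on $n,\lambda,\Lambda,\delta$ and a bound for $D^2F$ on this ball, such that any solution of $F(D^2v)=F(D^2P)$ in $B_1$ with $|v-P|\leq c$ satisfies $\|v-P\|_{C^{2,\alpha}(B_{1/2})}\leq\delta$.
\end{lemma}

The basic properties of \eqref{OP} do not depend on convexity.

\begin{lemma}\label{l-basic}
Let $u$ solve \eqref{OP} in $D$. Then $u\in C^1(D)$, and the following hold with universal $c,C$.
\begin{enumerate}
\item[(i)] If $u(y)=0$ and $B_{2r}(y)\subset D$, then $u\leq Cr^2$ and $|Du|\leq Cr$ in $B_r(y)$.
\item[(ii)] If $y\in\bar\Omega$ and $B_r(y)\subset\subset D$, then $\sup_{B_r(y)}u\geq cr^2$.
\item[(iii)] Every directional derivative of $u$ belongs to $S(\lambda,\Lambda,0)$ in $\Omega$.
\item[(iv)] Let $u_k$ be solutions in a ball, for operators with the same $\lambda,\Lambda$, each vanishing somewhere in a fixed compact subset. Then a subsequence converges in $C^1_{loc}$ to a solution $u$ for a limit operator. Limits of free boundary points are free boundary points. On each compact subset of the interior of $\{u=0\}$, $u_k$ vanishes for large $k$.
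\end{enumerate}
\end{lemma}

\begin{proof}
We have $0\leq F(D^2u)\leq1$ in the viscosity sense, so the Harnack inequality bounds $u$. The interior estimate \cite[Corollary 5.7]{CC} in the balls $B_d(x)$, $d=\dist(x,\{u=0\})$, gives the rest of (i) and local $C^{1,\alpha}$ bounds. For (ii) we may assume $y\in\Omega$, and we note that $u-|x-y|^2/(4n\Lambda)$ has no local maximum in $\Omega$. Statement (iii) follows from \cite[Proposition 5.5]{CC}. Statement (iv) follows from these bounds, the stability of viscosity solutions and (ii).
\end{proof}

The next two lemmas produce the operators in our examples.

\begin{definition}
Let $\cM$ be a manifold. A smooth map $H:\cM\to S^n$ is \emph{admissible} if $H(x)-H(y)$ is indefinite whenever $x\neq y$, and $dH(\xi)$ is indefinite for every tangent vector $\xi\neq0$.
\end{definition}

\begin{lemma}\label{l-ext}
Let $\cM$ be a closed manifold and let $H$ be admissible. Then $G\circ H=0$ for a uniformly elliptic $G\in C^\infty(S^n)$ with $G(M)=\tr M$ outside a compact set.
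\end{lemma}

\begin{proof}
Let $M^\circ$ be the traceless part of $M$. For traceless $X$ let $N(X)=-n\lambda_{\min}(X)$. This function is sublinear and is positive for $X\neq0$, and $M$ has a negative eigenvalue exactly when $\tr M<N(M^\circ)$. Call $\Phi$ \emph{$k$-Lipschitz} if $\Phi(X)-\Phi(Y)\leq kN(X-Y)$.

The map $H^\circ$ is an embedding, with image $\Sigma$ say. The normalized chords and tangent vectors of $H(\cM)$ form a compact set of indefinite matrices. Hence $\tr H=\Phi(H^\circ)$ for a smooth $k$-Lipschitz function $\Phi$ on $\Sigma$ with $k<1$. Below, $k$ may increase slightly at each step.

By the Hahn--Banach theorem and a partition of unity, $d\Phi$ extends to a smooth field along $\Sigma$ of linear forms bounded by $kN$. This defines a smooth extension $\Phi_1$ of $\Phi$ near $\Sigma$, affine along the normal spaces. It is $k$-Lipschitz on a small neighborhood $\mathcal V$ of $\Sigma$: for close pairs of points use the differential, and for the others use continuity. The function $\inf_{Y\in\mathcal V}(\Phi_1(Y)+kN(X-Y))$, truncated at a large level, is a bounded $k$-Lipschitz extension of $\Phi_1$. Its mollifications converge to $\Phi_1$ in $C^1_{loc}(\mathcal V)$. Patching one of them with $\Phi_1$, we obtain a smooth bounded $k$-Lipschitz extension $\Phi_2$ of $\Phi$.

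Let $G(M)=\tr M-\chi(M/R)\Phi_2(M^\circ)$, where $0\leq\chi\leq1$ is a cutoff equal to $1$ near $0$. For $P\geq0$ we have $N(P^\circ)\leq\tr P$, so $dG(P)\geq(1-k-C/R)\tr P$. It remains to take $R$ large.
\end{proof}

\begin{lemma}\label{l-cor}
Let $H:\cM\to S^n$ be an embedding of a closed manifold, let $\pi:\mathcal U\to\cM$ be smooth on a neighborhood $\mathcal U$ of $H(\cM)$ with $\pi\circ H=\mathrm{id}$, and let $\mu\in C_c^\infty(\mathcal U)$. Suppose that $H_\tau\to H$ and $E_\tau\to0$ in $C^\infty(\cM)$ as $\tau\to0$. For small $\tau$ set
\begin{equation}\label{e-R}
R_\tau=\mu\cdot\big(E_\tau\circ(\pi\circ H_\tau)^{-1}\circ\pi\big).
\end{equation}
Then $R_\tau\circ H_\tau=(\mu\circ H_\tau)E_\tau$. If $F$ has ellipticity constants $\lambda,\Lambda$, then $F-R_\tau$ has ellipticity constants $\lambda/2,2\Lambda$ for small $\tau$.
\end{lemma}

\begin{proof}
The maps $\pi\circ H_\tau$ tend to the identity in $C^\infty$. So they are diffeomorphisms for small $\tau$, and $R_\tau\to0$ in $C^1(S^n)$.
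\end{proof}

\section{Regularity at flat points}\label{S3}
We call a solution $u$ in $B_1$ \emph{$(\eta,\nu)$-flat} if
\[
0\in\Gamma,\qquad u(-\nu/2)=0,\qquad \dist(Du,\R\nu)\leq\eta\ \text{ in }B_1.
\]
A limit of $(\eta_k,\nu)$-flat solutions with $\eta_k\to0$ is a $C^1$ function of $x\cdot\nu$, with second derivative $\gamma_\nu$ where it is positive. It vanishes at $-\nu/2$ and $0$, hence between these points, and $0$ is on its free boundary. Therefore
\begin{equation}\label{e-lim}
\text{every such limit equals $h_\nu$ in $B_{1/2}$.}
\end{equation}

\begin{lemma}\label{l-imp}
Let $0<\alpha<\alpha_1$. There are $\rho,\eta_0>0$, depending only on $n,\lambda,\Lambda,\alpha$, and a universal $C$ such that if $u$ is $(\eta,\nu)$-flat with $0<\eta\leq\eta_0$, then $u_{0,\rho}$ is $(\rho^\alpha\eta,\nu')$-flat for some $\nu'$ with $|\nu'-\nu|\leq C\eta$.
\end{lemma}

\begin{proof}
Let $\rho<1/8$ be fixed below. Suppose that the conclusion fails for $(\eta_k,e_n)$-flat solutions $u_k$ with $\eta_k\to0$. By \eqref{e-lim} we may assume $u_k\to h_{e_n}$ in $C^1(B_{1/2})$. For $i<n$ let $v_k=D_iu_k/\eta_k$. Then $|v_k|\leq1$, and $|v_k|$ is a subsolution for $M^+$ in $B_1$ because $v_k$ vanishes on $\{u_k=0\}$. Moreover $v_k=0$ in $B_{2/5}\cap\{x_n\leq-\delta_k\}$ with $\delta_k\to0$. A barrier gives
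\[
|v_k|\leq C(x_n+\delta_k)^+\quad\text{in }B_{1/3}.
\]
Together with the interior H\"older estimate, this shows that a subsequence of $v_k$ converges uniformly in $B_{1/4}$. The limit vanishes for $x_n\leq0$ and belongs to $S(\lambda,\Lambda,0)$ in $B_{1/4}^+$.

Apply Lemma \ref{l-Kr} and recall that $D_nu_k\to\gamma_{e_n}x_n^+$. We obtain constants $|a_i|\leq C$ with
\[
|D_iu_k-\eta_ka_iD_nu_k|\leq\eta_k\big(C\rho^{1+\alpha_1}+o(1)\big)\quad\text{in }B_\rho.
\]
Let $\nu_k'$ be the unit vector in the direction $(\eta_ka,1)$. If $\rho$ is small and $k$ is large, then $\dist(Du_k,\R\nu_k')\leq\rho^{1+\alpha}\eta_k$ in $B_\rho$. Also $u_k(-\rho\nu_k'/2)=0$ by Lemma \ref{l-basic}(iv). This is a contradiction.
\end{proof}

\begin{lemma}\label{l-graph}
Let $0<\alpha<\alpha_1$ and let $u$ be a solution with $\|u-h_{e_n}\|_{C^1(B_4)}\leq\eta$, where $\eta$ is small. Then $\Omega\cap B_1=\{x_n>g(x')\}\cap B_1$ with $\|Dg\|_{C^\alpha}\leq C\eta$. For $y\in\Gamma\cap B_1$ with inner normal $\nu(y)$,
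\begin{equation}\label{e-all}
\|u_{y,r}-h_{\nu(y)}\|_{C^1(B_1)}\leq\varpi(\eta r^\alpha),\quad\forall~0<r\leq1/2.
\end{equation}
The constants and the modulus of continuity $\varpi$ depend only on $n,\lambda,\Lambda,\alpha$.
\end{lemma}

\begin{proof}
In $B_3$ we have $u>0$ for $x_n>C\sqrt\eta$, and $u=0$ for $x_n<-C\sqrt\eta$ by Lemma \ref{l-basic}(ii). So $u_{y,1}$ is $(\eta,e_n)$-flat for every $y\in\Gamma\cap B_2$. By Lemma \ref{l-imp}, $u_{y,\rho^k}$ is $(\rho^{k\alpha}\eta,\nu_k)$-flat, and $|\nu_k-\nu(y)|\leq C\eta\rho^{k\alpha}$ for some unit vector $\nu(y)$. With \eqref{e-lim}, this gives \eqref{e-all}. It also gives
\[
\dist(Du,\R\nu(y))\leq C\eta r^{1+\alpha}\quad\text{in }B_r(y),\quad 0<r\leq1.
\]
Let $z\in\Gamma\cap B_2$ and $r=|y-z|\leq1/4$. At the point $y+r\nu(y)/2$ we have $|Du|\geq cr$. Using the last inequality there, for both $y$ and $z$, we get $|\nu(y)-\nu(z)|\leq C\eta r^\alpha$. By \eqref{e-all} and Lemma \ref{l-basic}(ii),
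\[
|(z-y)\cdot\nu(y)|\leq C\varpi(2\eta r^\alpha)^{1/2}\,r.
\]
Thus each vertical line through $B_1$ meets $\Gamma\cap B_2$ exactly once, and the resulting graph is differentiable with normal $\nu$.
\end{proof}

\begin{lemma}\label{l-Liou}
If $u$ solves \eqref{OP} in $\R^n$, $0\in\Gamma$ and $u=0$ in $\{x_n\leq0\}$, then $u=h_{e_n}$.
\end{lemma}

\begin{proof}
Fix $e\perp e_n$. By Lemma \ref{l-basic}(i), $m=\sup_{x_n>0}u_e/x_n$ is finite. Suppose that $m>0$, and let $y_k+r_ke_n$ be a maximizing sequence with $y_k\perp e_n$. A subsequence of $u_{y_k,r_k}$ converges to a solution $U$ with $U_e\leq mx_n$ in $\{x_n>0\}$ and with equality at $e_n$. Wherever equality holds we have $U_e>0$, hence $U>0$. By the strong maximum principle the set of these points is open and closed in $\{x_n>0\}$. So $U_e\equiv mx_n$ there, which contradicts $U\geq0$.

Hence $u_e\leq0$ for all $e\perp e_n$, and $u$ depends only on $x_n$. Since $0\in\Gamma$, $u=h_{e_n}$.
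\end{proof}

\noindent\textbf{Proof of Theorem \ref{t-flat}.}
Let $\eta$ be as in Lemma \ref{l-graph}. For some $k$, the choice $\eps_0=k^{-n-1}$ forces $\|u_{0,1/k}-h_{e_n}\|_{C^1(B_4)}\leq\eta$. Otherwise a limit of counterexamples would contradict Lemma \ref{l-Liou}. So Lemma \ref{l-graph} gives the $C^{1,\alpha}$ graph.

Let $y\in\Gamma\cap B_{r_0}$ and $v=u-\frac12\gamma_\nu((x-y)\cdot\nu)^2$. Then $F(D^2v+\gamma_\nu\,\nu\otimes\nu)-1=0$ in $\Omega$, $Dv(y)=0$, and $|v|\leq C|x-y|^{2+2\alpha}$ on $\Gamma$ near $y$. Lemma \ref{l-LZ} applies after scaling, and its polynomial is zero by \eqref{e-all}. This proves \eqref{e-exp}.

If $F$ is smooth, use \eqref{e-exp} and Lemma \ref{l-Sa} in the balls $B_{d/2}(x)$, where $d=\dist(x,\Gamma)=|x-y|$. We find that $u$ is $C^2$ in $\Omega$ near $\Gamma$, and that $D^2u(x)-\gamma_\nu\,\nu\otimes\nu\to0$ uniformly as $d\to0$. So $u$ is $C^2$ up to the $C^1$ hypersurface $\Gamma$, on which it has zero Cauchy data, and $F(0)\neq1$. Under these hypotheses $\Gamma$ is $C^\infty$ by \cite[Theorem 1]{KN}.\qed

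\section{Regularity in the plane}\label{S4}
For $n=2$, viscosity solutions of $F(D^2u)=1$ satisfy interior $C^{2,\alpha}$ estimates by Nirenberg's theorem (see \cite{Ni} and \cite[Chapter 4]{FR}).

\begin{lemma}\label{l-conv}
A solution of \eqref{OP} in $\R^2$ with $0\in\Gamma$ is convex.
\end{lemma}

\begin{proof}
By Lemma \ref{l-basic}(i) and the interior estimate, $Du$ is Lipschitz. Also $D^2u=0$ almost everywhere in $\{u=0\}$. Suppose that $\inf_\Omega u_{ee}=-m<0$ for some $e$. Let $x_k$ be a minimizing sequence and $d_k=\dist(x_k,\{u=0\})$. A subsequence of $u_{x_k,d_k}$ converges to a solution $U$, and the convergence is locally $C^2$ in $B_1\cup\{U>0\}$. So $U_{ee}\geq-m$ in $\{U>0\}$ and $U_{ee}(0)=-m$. In particular $U(0)>0$. Let $D$ be the component of $\{U>0\}$ containing $0$.

A difference quotient $v$ of $U$ satisfies $M^-(D^2v)\leq0\leq M^+(D^2v)$, hence $|D^2v|^2\leq-C\det D^2v$. This says that $v_1-iv_2$ is quasiregular with a universal constant. So is its locally uniform limit $U_{e1}-iU_{e2}$, which is therefore open or constant in $D$ (see \cite[Chapter 5]{AIM}). Since $U_{ee}$ attains its minimum, $U_{ee}\equiv-m$ in $D$. Then $t\mapsto U(te)$ reaches zero with nonzero slope. This is impossible for a nonnegative $C^1$ function.
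\end{proof}

\noindent\textbf{Proof of Theorem \ref{t-plane}.}
Some blow-up $u_0$ at $0$ has a contact set of positive measure. This set is convex by Lemma \ref{l-conv}, so its closed tangent cone $T$ at $0$ has interior points. Let $U$ be a blow-up of $u_0$ at $0$. It is also a blow-up of $u$. The convex set $\{U=0\}$ contains $T$, and its interior lies in $T$ by Lemma \ref{l-basic}(iv). So $\{U=0\}=T$, and $T\neq\R^2$.

Suppose that $T$ is not a half-plane. After a rotation, $-e_2$ bisects $T$ and $T\setminus\{0\}\subset\{x_2<0\}$. By convexity $v=U_2\geq0$, and by the strong maximum principle $v>0$ outside $T$. Let $m(r)=\inf_{B_r^+}v/x_2$. The Hopf lemma and Lemma \ref{l-basic}(i) give $0<m(r)\leq C$.

By the Harnack inequality in $\R^2\setminus T$, we have $v\geq c\,m(r)r$ in $B_r^+\setminus B_{r/4}$, with $c\in(0,1)$ independent of $r$. Hence the function $v-m(r)x_2$, which is nonnegative in $B_r^+$, is at least $c\,m(r)r/2$ at the point $(r/2,cr/2)$. The Harnack inequality and the Hopf lemma in $B_r^+$ give $m(r/2)\geq(1+c')m(r)$, with $c'>0$ independent of $r$. This contradicts $m\leq C$.

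So $T$ is a half-plane. By Lemma \ref{l-basic}(iv), Theorem \ref{t-flat} applies to $u_{0,r}$ for some small $r$.\qed

\section{Failure of regularity for $n\geq3$}\label{S5}
The main part of this section is the proof of the following result.

\begin{proposition}\label{p-w}
There exist $0<\theta<1$ and $w\in C^\infty(\R^3\setminus\{0\})$ with $w(\theta X)=\theta^2w(X)$ such that
\begin{enumerate}
\item[(a)] $D^2w$ is admissible on the closed manifold $\cM=(\R^3\setminus\{0\})/(X\sim\theta X)$;
\item[(b)] $w\geq0$ on a plane through $0$, and $w=0$ on an open disc in this plane.
\end{enumerate}
\end{proposition}

The idea is as follows. As we move inward through one building block, one diagonal entry of the Hessian increases by a large amount. At the center of the block we insert a copy, with the axes permuted and the sign reversed. After six steps the Hessian has gone around a hexagon formed by edges of a cube and is back at its starting point.

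We write points as $X=(x,y,z)$ and vectors as $(\xi,\eta,\zeta)$, and we set $\rho=(x^2+y^2)^{1/2}$. We choose first a small $\delta$, then a large $L$, and finally a small $\eps$. We put $\beta=\eps^{2/3}$. The constants $c,C$ are absolute, while $C_1$ may depend on $\delta$ and $L$. The symbol $o(1)$ refers to $\eps\to0$ and is uniform in the points considered.

Fix smooth functions $\chi(x,y)$ and $\vartheta(x)$ with values in $[0,1]$. Let $\chi$ be supported in $(-\frac12,\frac12)^2$ and equal to $1$ on $[-\frac14,\frac14]^2$. Let $\vartheta=0$ on $[-1,1]$ and $\vartheta=1$ outside $[-2,2]$. Take $\omega\in C_c^\infty((-L,L))$ with $\omega(p)=p^2/2$ for $|p|\leq1$ and
\begin{gather*}
0\leq\omega\leq p^2/2,\qquad -C/L\leq\omega''<1\ \text{ for }|p|>1,\\
|\omega^{(k)}(p)|\leq C(1+|p|)^{1-k}\quad(0\leq k\leq3).
\end{gather*}
Such an $\omega$ is the product of a fixed convex function, affine for $|p|\geq2$, and a cutoff at scale $L$. Define
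\begin{gather*}
g_0=1+\beta x^2,\qquad g_1=\eps+y^2+x^4\vartheta(x/\sqrt\eps),\\
v(x,y,p)=xyp+\delta\Big(g_0\frac{p^2}{2}-\chi\,(g_0-g_1)\,\omega(p)\Big).
\end{gather*}
On $[-\frac12,\frac12]^2$ we have $g_1<1\leq g_0$, both functions are bounded in $C^3$ by $C$, and
\begin{equation}\label{e-vpp}
g_1\geq c(\eps+\rho^4)\geq c\sqrt\eps\,\rho^2,\qquad \delta g_1\leq v_{pp}\leq\delta(1+C/L).
\end{equation}
Let
\[
K^*=[-\tfrac12,\tfrac12]^2\times[-L,L],\qquad Z^*=[-\sqrt\eps,\sqrt\eps]^2\times[-1,1].
\]
Outside $K^*$ we have $v=xyp+\delta g_0p^2/2$. On $Z^*$ we have $v=xyp+\delta(\eps+y^2)p^2/2$.

\begin{lemma}\label{l-v}
$D^2v$ is admissible on $\R^3$.
\end{lemma}

\begin{proof}
Let $D$ be the difference of the Hessians at two distinct points. Outside $K^*$,
\begin{gather*}
v_{xx}=\delta\beta p^2,\quad v_{yy}=0,\quad v_{pp}=\delta(1+\beta x^2),\\
v_{xy}=p,\quad v_{yp}=x,\quad v_{xp}=y+2\delta\beta xp.
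\end{gather*}

\emph{Case 1: both points are outside $K^*$.} Then $D_{yy}=0$. If $D$ were semidefinite, then $D_{xy}=D_{yp}=0$, so the points would have the same $p$ and $x$. Then $D_{xx}=0$, hence $D_{xp}=0$, and the points would coincide. The same argument applies to the directional derivatives of $D^2v$ outside $K^*$.

\emph{Case 2: one point is in $K^*$, and the other, $(x,y,p)$, is outside $[-S,S]^3$.} Here $S=C_0L$ with a large absolute $C_0$. On $K^*$ we have $|D^2v|\leq CL$. So
\begin{gather*}
|D_{yy}|\leq CL,\quad |D_{xx}|\leq\beta p^2+CL,\quad |D_{pp}|\leq\beta x^2+CL,\\
|D_{xy}|\geq|p|-CL,\quad |D_{yp}|\geq|x|-CL,\quad |D_{xp}|\geq|y|-2\beta|xp|-CL.
\end{gather*}
For small $\beta$, the $(x,y)$ minor is negative if $|p|\geq S$, and the $(y,p)$ minor is negative if $|x|\geq S$. Otherwise $|y|\geq S$ and the $(x,p)$ minor is negative.

\emph{Case 3: both points are in $[-S,S]^3$.} Let $p,\tilde p$ be their last coordinates and let $\ell=\max(1,|p|,|\tilde p|)$. If $|p-\tilde p|>\ell/2$, the $(x,y)$ block of $D$ is $2(p-\tilde p)\xi\eta+O(\delta\ell)$, which is indefinite. Otherwise, the bounds on $\omega$ show that along the segment joining the points, the third derivatives of $v(x,y,\ell q)/\ell$ differ from those of $xyq$ by at most $C\delta$. For two points at distance $d$, the Hessians of $xyq$ differ by a traceless matrix of norm at least $cd$. So $D$ is indefinite if $\delta$ is small. The same argument covers the directional derivatives of $D^2v$ in the cube.
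\end{proof}

Our building block is the partial Legendre transform
\[
U(x,y,z)=\max_p\,\big(pz-v(x,y,p)\big).
\]
The map $(x,y,p)\mapsto(x,y,v_p)$ is a diffeomorphism of $\R^3$. We use it to regard $p$ as a function of $X$, and we denote the images of $K^*,Z^*$ by $K,Z$. The Hessian $N(X)=D^2U(X)$ is the form
\begin{equation}\label{e-N}
N(X)=a(\zeta-b_1\xi-b_2\eta)^2-B(\xi,\eta),
\end{equation}
where $a=1/v_{pp}$, $b=(v_{xp},v_{yp})$ and $B=D^2_{x,y}v$.

The forms $D^2v/2$ and $N/2$ are themselves partial Legendre transforms of each other, and this operation reverses the order in both directions. Its differential is minus a congruence. Therefore Lemma \ref{l-v} gives:
\begin{equation}\label{e-adm}
N\text{ is admissible on }\R^3.
\end{equation}
Since $D\chi=0$ for $\rho\leq1/4$, direct differentiation gives
\begin{equation}\label{e-bB}
|b-(y,x)|\leq C\delta\rho,\qquad \|B-2p\xi\eta\|\leq C\delta|p|\qquad\text{for }|p|\leq L.
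\end{equation}
By \eqref{e-vpp}, it follows that on $K$,
\begin{equation}\label{e-tilt}
t(X):=\delta\eps a\in(0,1],\qquad \beta a|b|^2\leq C_1\beta/\sqrt\eps=o(1).
\end{equation}

Next we describe the self-similarity. Put
\[
U_0=\frac{(z-xy)^2}{2\delta(1+\beta x^2)},\qquad U_1=\frac{(z-xy)^2}{2\delta(\eps+y^2)},\qquad q=\frac{x^2+z^2/\eps}{2\delta}.
\]
Then $U=U_0$ outside a compact subset of the interior of $K$, and $U=U_1$ on $Z$. Let
\[
T(x,y,z)=\big(-\eps z,\ \sqrt{\eps\beta}\,x,\ \eps^{3/2}\beta^{-1/2}y\big),\qquad \cT f=\eps^2f\circ T^{-1}.
\]
We apply $\cT$ both to functions and to quadratic forms. We have $T^3=-\eps^3I$, so $\cT^3$ is the identity on quadratic forms. Moreover,
\begin{equation}\label{e-T}
\cT(\zeta^2)=\xi^2,\qquad\cT(\xi^2)=\eps\eta^2/\beta,\qquad\cT(\eta^2)=\beta\zeta^2/\eps.
\end{equation}
The identity $\eps(z-xy)^2+(\eps x+yz)^2=(\eps+y^2)(z^2+\eps x^2)$ says that
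\begin{equation}\label{e-corner}
U_1=q-\cT U_0.
\end{equation}

The set $Z$ is given by $|x|,|y|\leq\sqrt\eps$ and $|z-xy|\leq\delta(\eps+y^2)$. The coordinates of a point of $TK$ are $O(\eps)$, $O(\eps^{5/6})$ and $O(\eps^{7/6})$. So $TK$ lies in the interior of $Z$, and the sets $A_j=T^j(K\setminus TK)$, $j\in\mathbb Z$, partition $\R^3\setminus\{0\}$. Define $W$ by
\[
W=U\ \text{ on }A_0,\qquad W=q-\cT W\ \text{ on }\R^3\setminus\{0\}.
\]
By \eqref{e-corner}, $W$ is smooth. Since $\sum_{j=0}^5(-\cT)^jq=0$, we have $W=\cT^6W$. That is, $W(\theta X)=\theta^2W(X)$ with $\theta=\eps^6$.

Let $N_0=\zeta^2/(\delta\eps)$ and $N_1=\zeta^2/\delta$. For $Y\in A_0$, the Hessians $H_j(Y)=D^2W(T^jY)$ satisfy
\begin{equation}\label{e-rec}
H_0(Y)=N(Y),\qquad H_{j+1}(Y)=N_0-\cT(H_j(Y)-N_1).
\end{equation}
By \eqref{e-corner} we also have, for $X\in Z\setminus TK$,
\begin{equation}\label{e-back}
N(X)=N_0-\cT(N(T^{-1}X)-N_1),\qquad T^{-1}X\notin K.
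\end{equation}
The errors below are measured by the form
\[
d=\eps\eta^2/\beta+\beta\zeta^2/\eps=o(1)\,(\eta^2+\zeta^2/\eps).
\]

\begin{lemma}\label{l-dir}
\begin{enumerate}
\item[(i)] If $X\notin Z$, then $N(X)\geq1$ at some vector $(\xi,\eta,0)$ with $|\xi|,|\eta|\leq1$.
\item[(ii)] Given $C_1$, the following holds for small $\eps$. If $X\in K\setminus Z$ and $\Pi$ is a two-dimensional subspace on which $\xi^2\leq C_1d$, then $N_0-N(X)>C_1d$ at some vector of $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $1\leq|p|\leq L$, take $(\xi,\eta)=(-\operatorname{sign}p,1)$. Then $N\geq-B\geq(2-C\delta)|p|$. If $|p|\geq L$, take $(-1/p,1)$. Then $N\geq2-\delta\beta$. If $|p|\leq1$, then $\rho\geq\sqrt\eps$, so $v_{pp}\leq C\delta\rho^2$. Also $|b|\geq\rho/2$. At $(\xi,\eta)=b/|b|$ we get $N\geq c/\delta-C\geq1$.

(ii) Consider any sequence $\eps\to0$, with corresponding $X$ and $\Pi$. Each $\Pi$ is a graph over the variables $(\eta,\zeta)$. It suffices to find, along a subsequence, vectors of $\Pi$ with $\eta^2+\zeta^2/\eps=1$ at which $N_0-N(X)$ has a positive lower bound. For such vectors $\xi\to0$.

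Suppose that $t(X)\leq1/2$. Take $\eta=0$ and $\zeta=\sqrt\eps$, so that $\xi^2\leq C_1\beta$. By \eqref{e-N} and \eqref{e-tilt}, $N_0-N(X)=(1-t)/\delta+o(1)$, as required.

Suppose that $t(X)>1/2$, i.e., $v_{pp}<2\delta\eps$. By \eqref{e-vpp}, $|y|<\sqrt\eps$ and $x\to0$. Thus $\chi=1$ near $(x,y)$, and $v_{pp}=\delta(g_0(1-\omega'')+g_1\omega'')$. This forces $\omega''(p)\to1$, so we may assume $p\to p_*\in[-1,1]$. Take a normalized vector of $\Pi$ with $\zeta=b_1\xi+b_2\eta$. Since $v_{yy}=2\delta\omega(p)$, at this vector
\[
N_0-N(X)=\frac{\zeta^2}{\delta\eps}+\delta p_*^2\eta^2+o(1).
\]
If this tends to zero along a subsequence, then $\zeta/\sqrt\eps\to0$, $|\eta|\to1$ and $p_*=0$. As $X\notin Z$, we must then have $|x|>\sqrt\eps>|y|$. By \eqref{e-bB}, $|b_2|\geq|x|/2$ and $|b_1|\leq2|x|$. So $|\zeta|\geq|x|/4\geq\sqrt\eps/4$, a contradiction.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{p-w}.}
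We take $w=z^2/(2\delta\eps)-W$.

\emph{Proof of (a).} It is enough to treat $W$. The directional derivatives of $D^2W$ are indefinite by \eqref{e-adm}. The affine map in \eqref{e-rec} has order six and preserves indefiniteness of differences. So it remains to show that
\[
D_j=H_j(Y)-N(X),\qquad X,Y\in A_0,\quad j=0,1,2,3,
\]
is indefinite, where $X\neq Y$ if $j=0$. For $j=0$ this is \eqref{e-adm}.

Let $j=1$. On $K$ we have $|b|\leq C$, $\|B\|\leq CL$ and, for large $L$, $a\geq1/\delta-1/8$. Hence
\[
N(Y)-N_1\geq-\zeta^2/4-C_1(\xi^2+\eta^2),
\]
and $N(Y)-N_1\leq C_1(\xi^2+\eta^2)$ on the plane $\zeta=b_1\xi+b_2\eta$. Put $V=\cT(N(Y)-N_1)$, so that $H_1(Y)=N_0-V$. By \eqref{e-T},
\begin{gather}
V\geq-\xi^2/4-C_1d,\label{e-V1}\\
V\leq C_1d\quad\text{on a plane on which }\xi^2\leq C_1d.\label{e-V2}
\end{gather}
Lemma \ref{l-dir}(i) and \eqref{e-V1} show that
\begin{equation}\label{e-neg}
H_1(Y)-N(X')\ \text{ takes a negative value, for every }X'\in\R^3\setminus Z.
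\end{equation}
If $X\notin Z$, then $D_1$ also takes a positive value, by \eqref{e-V2} and Lemma \ref{l-dir}(ii). If $X\in Z$, then \eqref{e-back} gives $D_1=\cT(N(T^{-1}X)-N(Y))$, which is indefinite by \eqref{e-adm}.

For $j=2,3$, note that $\cT$ permutes the forms
\[
\ell_0=\zeta^2/\eps,\qquad\ell_1=\xi^2/\eps,\qquad\ell_2=\eta^2/\beta
\]
cyclically. Let $\approx$ denote equality up to $o(1)(\ell_0+\ell_1+\ell_2)$. By \eqref{e-N} and \eqref{e-tilt}, $\delta N\approx t\ell_0$ on $K$. Also $N_1\approx0$. So \eqref{e-rec} gives
\begin{align*}
\delta D_2&\approx(1-t(X))\ell_0-\ell_1+t(Y)\ell_2,\\
\delta D_3&\approx(1-t(X)-t(Y))\ell_0-\ell_1+\ell_2.
\end{align*}
Thus $D_3$ is indefinite and $D_2$ takes a negative value.

It remains to find a positive value of $D_2$. If $X\in Z$, then $D_2=-\cT(H_1(Y)-N(T^{-1}X))$ by \eqref{e-back}, and we use \eqref{e-neg}. If $X\notin Z$, write $H_2(Y)=N_0-\cT(N_0-N_1)+\cT V$ and restrict to the plane $\xi=0$. There $\cT(N_0-N_1)=0$, and \eqref{e-V1} and \eqref{e-T} give
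\[
\cT V\geq-\frac{\eps\eta^2}{4\beta}-C_1\zeta^2\geq-C_1d.
\]
Lemma \ref{l-dir}(ii) now provides a positive value.

\emph{Proof of (b).} We use the plane $\{y=0\}$. On its intersection with $Z\setminus TK$ we have $W=U_1=z^2/(2\delta\eps)$, so $w$ vanishes on an open disc. We must show that $2\delta W\leq z^2/\eps$ on the whole plane.

From $0\leq\omega\leq p^2/2$ we get $(z-xy)^2/g_0\leq2\delta U\leq(z-xy)^2/g_1$ on $K$. With \eqref{e-vpp}, this gives on $K$
\[
\begin{aligned}
z^2-x^2&\leq2\delta U\leq z^2/\eps&&\text{if }y=0,\\
z^2&\leq2\delta U\leq z^2/\eps&&\text{if }x=0,\\
0&\leq2\delta U\leq y^2/(2\beta)&&\text{if }z=0.
\end{aligned}
\]
The map $T^{-1}$ permutes these three planes cyclically, in the order listed. On $A_j$ we have $W=\sum_{i=0}^{j-1}(-\cT)^iq+(-\cT)^jU$. On $\{y=0\}$ we have $2\delta\cT q=x^2/\eps$ and $2\delta\cT^2q=z^2$. Using \eqref{e-T}, we obtain the following upper bounds for $2\delta W$ on $A_j\cap\{y=0\}$:
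\[
\begin{array}{c|c|c|c}
j=0,1&j=2&j=3&j=4,5\\ \hline
\dfrac{z^2}{\eps}\rule{0pt}{22pt}&\dfrac{z^2}{\eps}+x^2-\dfrac{x^2}{2\eps}&\dfrac{z^2}{\eps}+2x^2-\dfrac{x^2}{\eps}&z^2
\end{array}
\]
All of them are at most $z^2/\eps$. The other $j$ follow by scaling.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{t-three}.}
It suffices to treat $n=3$. For larger $n$ we let $u$ be independent of the new variables and add their Laplacian to $F$. We return to the notation $x=(x',x_3)$ and let $\{x_3=0\}$ be the plane in Proposition \ref{p-w}.

\emph{Step 1: a nonnegative solution that vanishes on a surface.} Let $w_0(x)=w(x',0)\psi(x_3/|x'|)$, where $\psi\geq0$ is a cutoff equal to $1$ near $0$. Then $w_0\geq0$, and both $w_0$ and $m=(w-w_0)/x_3$ are smooth on $\R^3\setminus\{0\}$. For small $\kappa>0$ put $\sigma=x_3+\kappa m$ and
\[
u_0=\frac{\sigma^2}{2}+\kappa w_0=\frac{x_3^2}{2}+\kappa\Big(w+\frac{\kappa m^2}{2}\Big).
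\]
Then $u_0\geq0$ and $u_0(\theta x)=\theta^2u_0(x)$.

Lemma \ref{l-ext} gives $G$ with $G(D^2w)=0$. Lemma \ref{l-cor}, with $\mu=1$ near $D^2w(\cM)$, corrects it to an operator $G_\kappa$ with $G_\kappa(D^2(w+\kappa m^2/2))=0$. Let
\[
F_0(M)=1+\kappa\,G_\kappa\big((M-e_3\otimes e_3)/\kappa\big).
\]
Then $F_0(D^2u_0)=1$, and $F_0(M)=\tr M$ outside a ball of radius $O(\kappa)$ around $e_3\otimes e_3$. The ellipticity constants do not depend on $\kappa$. Fix $\kappa$ so small that $F_0(0)=0$, $D_3\sigma\geq1/2$, $H=D^2u_0$ embeds $\cM$, and the surface $\{\sigma=0\}$ passes through the interior of $\{w_0=0\}$.

Let $\mathcal O$ be a small cylinder around a point of this surface, disjoint from its dilates by powers of $\theta$, in which $u_0=\sigma^2/2$. On $\Gamma_0=\mathcal O\cap\{\sigma=0\}$ we have $H=\gamma_\nu\,\nu\otimes\nu$, where $\nu$ is the normal and $\gamma_\nu$ refers to $F_0$. Since $H$ is an immersion, the Gauss map of $\Gamma_0$ is a local diffeomorphism.

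\emph{Step 2: opening a lens.} Take $\phi\in C_c^\infty(\mathcal O)$ with $\phi\geq0$ and $\phi>0$ at the center. For small $\tau\geq0$ let $s=\sigma-\tau\phi$ and $\Gamma_\tau=\mathcal O\cap\{s=0\}$, and use $(x',s)$ as coordinates. By ellipticity, $F_0(D^2u)=1$ has a unique formal solution $\sum_{k\geq2}a_k(x',\tau)s^k$. Indeed $2a_2|Ds|^2=\gamma_\nu$, and the other coefficients are found by differentiating the equation in $s$. The $a_k$ are smooth. By uniqueness, the series is $s^2/2$ if $\tau=0$ or if $x'$ is outside the projection of $\supp\phi$.

Borel's lemma, applied to the difference between this series and $s^2/2$, gives a function $u_\tau$ with this Taylor series on $\Gamma_\tau$. It is smooth in $(x,\tau)$, equals $u_0$ for $\tau=0$, and equals $u_0$ outside a fixed compact subset of $\mathcal O$. In $\mathcal O$ we have $u_\tau=(\frac12+O(\tau))s^2$. Define
\[
u=\begin{cases}u_\tau&\text{in }\mathcal O\cap\{\sigma>\tau\phi\},\\ 0&\text{in }\mathcal O\cap\{0\leq\sigma\leq\tau\phi\},\\ u_0&\text{in }\mathcal O\cap\{\sigma<0\}.\end{cases}
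\]
Repeat this in all the dilates $\theta^k\mathcal O$, and let $u=u_0$ elsewhere. Then $u\geq0$, $u(\theta x)=\theta^2u(x)$, and $Du$ is Lipschitz in $\R^3$.

\emph{Step 3: the operator.} Regard $\mathcal O$ as a subset of $\cM$ and let $H_\tau=D^2u_\tau$. Let $E_\tau=F_0(H_\tau)-1$ in $\mathcal O\cap\{s>0\}$, and $E_\tau=0$ elsewhere. Since $F_0(H_\tau)-1$ vanishes to infinite order on $\Gamma_\tau$, $E_\tau$ is smooth and tends to $0$ in $C^\infty(\cM)$. Let $R_\tau$ be given by \eqref{e-R}, where $\mu=1$ near $H(\cM)$ and $\mu$ is supported close to this set. Put $F=F_0-R_\tau$ for a small $\tau>0$. Then $F(0)=0$, and $F(D^2u)=1$ in $\mathcal O\cap\{s>0\}$ and in $\cM\setminus\mathcal O$.

We check that the equation is unchanged below the lens. For small $\tau$, every normal of $\Gamma_\tau$ is a normal of $\Gamma_0$, so $H_\tau(\Gamma_\tau)\subset H(\Gamma_0)$. Thus $\pi\circ H_\tau$ maps $\Gamma_\tau$ into $\Gamma_0$. Being $C^1$ close to the identity, it maps $\mathcal O\cap\{s>0\}$ into $\{\sigma>0\}$. By \eqref{e-R}, $R_\tau\circ H=0$ in $\mathcal O\cap\{\sigma<0\}$, as required.

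So $F(D^2u)=1$ classically in $\{u>0\}$, and $F(D^2u)\leq1$ almost everywhere. As $u\in C^{1,1}$, it solves \eqref{OP}. The interior of $\{u=0\}$ is the union of the dilates of the lens $\mathcal O\cap\{0<\sigma<\tau\phi\}$. This gives the remaining assertions.\qed

\section{A conical free boundary}\label{S6}
As before, it suffices to treat $n=5$. Write $x=(x',z)$ with $x'=(a,b)\in\mathbb C^2$, and let $e=(0,1)$. The Cartan cubic
\[
P=-z^3+\tfrac32z(2|a|^2-|b|^2)+\tfrac{3\sqrt3}{2}\operatorname{Re}(\bar ab^2)
\]
satisfies $\Delta P=0$ and $|DP|^2=9|x|^4$. By \cite{NTV}, $w=P/|x|$ solves a uniformly elliptic equation $G(D^2w)=0$. Let $W=w-\frac12x^TD^2w(e)x$.

\begin{lemma}\label{l-W}
$D^2W$ is admissible on the unit sphere. Moreover, $W\geq-C|x'|^2$, $W(-e)>0$, and $D^2W(y,1)e\neq0$ for all small $y\neq0$.
\end{lemma}

\begin{proof}
By the equation, every nonzero difference or directional derivative of $D^2w$ is indefinite. So we must show that $D^2w$ embeds the sphere. For $|x|=1$,
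\[
D^2w=D^2P-PI-DP\otimes x-x\otimes DP+3P\,x\otimes x.
\]
The two identities for $P$ give $D^2P\,DP=18|x|^2x$ and $\sum P_{ij}^2=126|x|^2$. Hence $\sum_{i,j}P_{ijk}w_{ij}=90x_k+6PP_k$ on the sphere. This is the gradient of $45|x|^2+3P^2$, whose Hessian is at least $(90-6\sqrt{126})I>0$ on $\bar B_1$. So this linear function of $D^2w$ is already an embedding.

Next, $W(-e)=2$ and $W(y,1)=Q_3+Q_4+O(|y|^5)$, where $y=(a,b)$ and
\[
Q_3=\tfrac{3\sqrt3}{2}\operatorname{Re}(\bar ab^2),\qquad Q_4=-\tfrac38|y|^4-\tfrac34|y|^2(2|a|^2-|b|^2).
\]
This gives the lower bound for $W$. By homogeneity, $D_yW_z(y,1)=-DQ_3-2DQ_4+O(|y|^4)$. Since $|DQ_3|\geq c|b||y|$, at a zero of this vector we would have $b=O(|y|^2)$. But then its $a$ component is $15|a|^2a+O(|y|^4)\neq0$.
\end{proof}

Let $G$ be given by Lemma \ref{l-ext} for $D^2W$, with ellipticity constants $\lambda,\Lambda$. For small $\delta>0$ put
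\[
u_0=\frac{|x'|^2}{8}+\delta W,\qquad F_\delta(M)=1+\delta\,G\Big(\frac{M-M_0}{\delta}\Big),\qquad M_0=\tfrac14\operatorname{diag}(1,1,1,1,0).
\]
Then $F_\delta(D^2u_0)=1$ away from $0$, and $F_\delta(M)=\tr M$ for $\|M-M_0\|\geq C\delta$. Also $u_0\geq|x'|^2/16$, and $u_0$ vanishes only on the ray through $e$. We now thicken this ray.

Let $\cC=\{|x'|<\sigma z\}$, where $\sigma\leq\lambda/(2\Lambda)$ is so small that $D^2W(y,1)e\neq0$ for $0<|y|\leq\sigma$. The function $\psi=z^2-\Lambda|x'|^2/\lambda$ satisfies
\[
\psi\geq z^2/2,\qquad M^+(D^2\psi)\leq0,\qquad M^+(D^2(z\psi))\leq0\qquad\text{in }\cC.
\]
For small $\tau>0$, solve \eqref{OP} for $F_\delta$ in $\cC\cap\{z<R\}$ by Perron's method, with boundary value $(u_0-\tau\psi)^+$. Letting $R\to\infty$ and using comparison, we obtain a solution $u_\tau$ in $\cC$ with
\[
(u_0-\tau\psi)^+\leq u_\tau\leq u_0\ \text{ in }\cC,\qquad u_\tau=u_0-\tau\psi\ \text{ on }\partial\cC.
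\]
The barriers $\eps z\psi$ show that it is the only solution of quadratic growth with this boundary value. So $u_\tau$ is homogeneous of degree two. Let $K=\{y\,|\,u_\tau(y,1)=0\}$ and $s=\max_K|y|$. Then $0\in K$ and $s\leq4\sqrt\tau$.

\begin{lemma}\label{l-K}
If $\delta$ and $\tau$ are small, $K$ is a smooth uniformly convex body.
\end{lemma}

\begin{proof}
First, $s>0$. Otherwise $u_0-u_\tau$ would be a positive function of class $S(\lambda,\Lambda,0)$ off the axis. It is at most $u_0=O(|x'|^2)$, which contradicts the Hopf lemma.

Let $\delta,\tau\to0$ along any sequence, and let $U=(u_\tau)_{e,s}$. A subsequence converges to a solution $U_\infty$ of \eqref{OP} for the Laplacian. It is independent of $z$, by the homogeneity of $u_\tau$. The function $|x'|^2/8-U_\infty$ on $\R^4$ is nonnegative, and its Laplacian is bounded and supported in the closed unit ball. By Liouville's theorem it is a constant plus a Newtonian potential, so it has a limit at infinity. Comparing $U_\infty$ with its rotations, we see that $U_\infty$ is radial. It vanishes at a point of the unit sphere, is subharmonic, and satisfies $\Delta U_\infty=1$ for $|x'|>1$. Hence its contact set is $\{|x'|\leq1\}$.

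Therefore Lemma \ref{l-graph} applies to $U$, at a fixed small scale, around each point of $\{|x'|=1,z=0\}$. There the free boundaries are graphs with uniform $C^{1,\alpha}$ bounds. The operator $F_\delta$ is the trace on a fixed neighborhood of the matrices $\nu\otimes\nu$. So \eqref{e-all} and Lemma \ref{l-Sa} show that $\Delta U=1$ in $\{U>0\}$ within a fixed distance of these graphs. By \eqref{e-all} again, the derivative of $U$ in the direction of the graph's axis is positive there.

In a $C^{1,\alpha}$ domain, the quotient of two harmonic functions vanishing on a boundary portion, with positive denominator, satisfies a $C^{1,\alpha}$ estimate up to this portion \cite{DS}. Applied to the derivatives of $U$, this bounds the free boundaries in $C^{2,\alpha}$. So $\partial K/s$ converges to the unit sphere in $C^2$. It is smooth by Theorem \ref{t-flat}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t-cone}.}
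Fix a small $\delta$ and let $\tau\to0$. By Lemma \ref{l-Sa} in small balls and the Schauder estimates, $u_\tau\to u_0$ in $C^\infty$ on compact subsets of $\cC$ that avoid the axis. Take a cutoff $0\leq\chi(y)\leq1$, equal to $1$ for $|y|\leq\sigma/2$ and to $0$ for $|y|\geq3\sigma/4$. Let
\[
u=u_0+\chi(x'/z)(u_\tau-u_0)\ \text{ in }\cC,\qquad u=u_0\ \text{ elsewhere}.
\]
The contact set of $u$ is the cone over $K$. Away from $0$, $u$ solves \eqref{OP} for $F_\delta$, except in the cone over
\[
A=\{x\in\partial B_1\,|\,\sigma z/2\leq|x'|\leq3\sigma z/4\}.
\]
Let $E_\tau=F_\delta(D^2u)-1$ on $A$, and $E_\tau=0$ on the rest of $\cM=\partial B_1$. Then $E_\tau\to0$ in $C^\infty(\cM)$.

Let $H=D^2u_0$. On $A$ we have $He=\delta\,D^2We\neq0$. So in Lemma \ref{l-cor} we can take $\mu=1$ near $H(A)$ and $\supp\mu\subset\{|Me|>\kappa\}$ for some $\kappa>0$. By Lemma \ref{l-basic}(i), $|Du(y,1)|\leq C|y|$. Hence there is $\rho_0\in(0,\sigma/4)$, independent of $\tau$, such that
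\begin{equation}\label{e-sep}
Mx\neq Du(x)\quad\text{whenever }M\in\supp\mu,\ x=(y,1),\ |y|\leq\rho_0.
\end{equation}
Choose $H_\tau\to H$ in $C^\infty(\cM)$ with $H_\tau=D^2u$ outside $\{|x'|<\rho_0z\}$, and let $F=F_\delta-R_\tau$ for a small $\tau$. Then $F(0)=0$, and $F(D^2u)=1$ outside $\{|x'|\leq\rho_0z\}$.

Next we show that the modification is not seen at $x_0=(y_0,1)$ with $|y_0|\leq\rho_0$. Let a smooth $\varphi$ touch $u$ from above at $x_0$, and add a small multiple of $|x-x_0|^2$ to it. The function $\Psi(y,z)=z^{-2}\varphi(zy,z)$ satisfies $\Psi\geq u(y,1)$. At $(y_0,1)$ equality holds, $\Psi_z=0$ and $\Psi_{zz}>0$. So its minimum over $z$ near $1$ is a smooth function $\phi(y)$. The homogeneous function $\tilde\varphi=z^2\phi(x'/z)$ satisfies $u\leq\tilde\varphi\leq\varphi$ near $x_0$.

The matrix $M=D^2\tilde\varphi(x_0)$ satisfies $Mx_0=Du(x_0)$ by Euler's identity. By \eqref{e-sep}, $R_\tau(M)=0$. If $u(x_0)>0$, it follows that
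\[
F(D^2\varphi(x_0))\geq F(M)=F_\delta(M)\geq1.
\]
Test functions from below are treated in the same way, also at contact points. By homogeneity, $u$ solves \eqref{OP} for $F$ in $\R^5\setminus\{0\}$.

Finally, let $\varphi$ touch $u$ from below at $0$, and let $M=D^2\varphi(0)$. By homogeneity, $\frac12x^TMx\leq u$ everywhere. For some $t\geq0$, the function $\frac12x^T(M+tI)x$ touches $u$ from below at a point of $\partial B_1$. Hence $F(M)\leq F(M+tI)\leq1$, and the proof is complete.\qed

\begin{thebibliography}{99}
\bibitem{An} J. Andersson, Optimal regularity for the Signorini problem and its free boundary, Invent. Math. 204 (2016) 1--82.
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane, Princeton University Press, 2009.
\bibitem{C77} L. A. Caffarelli, The regularity of free boundaries in higher dimensions, Acta Math. 139 (1977) 155--184.
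\bibitem{C98} L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998) 383--402.
\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, Fully Nonlinear Elliptic Equations, American Mathematical Society, 1995.
\bibitem{Chu} B. Chu, On singular sets of fully nonlinear uniformly elliptic equations, arXiv:2608.18217.
\bibitem{DS} D. De Silva, O. Savin, A note on higher regularity boundary Harnack inequality, Discrete Contin. Dyn. Syst. 35 (2015) 6155--6163.
\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, Regularity Theory for Elliptic PDE, EMS Press, 2022.
\bibitem{FS} A. Figalli, H. Shahgholian, A general class of free boundary problems for fully nonlinear elliptic equations, Arch. Ration. Mech. Anal. 213 (2014) 269--286.
\bibitem{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977) 373--391.
\bibitem{Kr} N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations in a domain, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983) 75--108.
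\bibitem{Lee} K.-A. Lee, Obstacle problems for the fully nonlinear elliptic operators, Ph.D. thesis, New York University, 1998.
\bibitem{LZ} Y. Lian, K. Zhang, Boundary pointwise $C^{1,\alpha}$ and $C^{2,\alpha}$ regularity for fully nonlinear elliptic equations, J. Differential Equations 269 (2020) 1172--1191; arXiv:1901.06060.
\bibitem{LZ2} Y. Lian, K. Zhang, Boundary pointwise regularity and applications to the regularity of free boundaries, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{NTV} N. Nadirashvili, V. Tkachev, S. Vl\u{a}du\c{t}, A non-classical solution to a Hessian equation from Cartan isoparametric cubic, Adv. Math. 231 (2012) 1589--1597.
\bibitem{NV07} N. Nadirashvili, S. Vl\u{a}du\c{t}, Nonclassical solutions of fully nonlinear elliptic equations, Geom. Funct. Anal. 17 (2007) 1283--1296.
\bibitem{NV10} N. Nadirashvili, S. Vl\u{a}du\c{t}, Singular solution to special Lagrangian equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010) 1179--1188.
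\bibitem{Ni} L. Nirenberg, On nonlinear elliptic partial differential equations and H\"older continuity, Comm. Pure Appl. Math. 6 (1953) 103--156.
\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007) 557--578.
\bibitem{SY} O. Savin, H. Yu, Regularity of the singular set in the fully nonlinear obstacle problem, J. Eur. Math. Soc. 25 (2023) 571--610.
\bibitem{Sch} D. G. Schaeffer, Some examples of singularities in a free boundary, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977) 133--144.
\bibitem{SS} L. Silvestre, B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, Comm. Partial Differential Equations 39 (2014) 1694--1717.
\bibitem{WY} D. Wang, Y. Yuan, Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems, Amer. J. Math. 135 (2013) 1157--1177.
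\end{thebibliography}

\end{document}
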